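# Stability of convection rolls between rigid plates: the Busse balloon near onset

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Boussinesq convection in an infinite three-dimensional layer with no-slip plates. For every Prandtl number, we prove that just above onset there is a band of rolls that are nonlinearly stable against localized three-dimensional perturbations. We determine the band sharply: it is bounded on one side by an analytic zigzag curve, and on the other by the Eckhaus or the cross-roll threshold. This proves the stability of rolls predicted formally by Schlüter, Lortz and Busse in 1965. The proof uses no spectral hypotheses and no computer assistance.

## 1. The problem and the results

In the layer $\Omega=\{(x,z):x\in\mathbb R^2,\ 0<z<\pi\}$, the deviation $U=(u,\theta)$ from the conducting state satisfies

$$
P^{-1}(u_t+u\cdot\nabla u)+\nabla\varpi=\Delta u+r\theta\hat z,\qquad
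\theta_t+u\cdot\nabla\theta=\Delta\theta+ru_3,\qquad \nabla\cdot u=0, \tag{1}
$$

with $u=0$ and $\theta=0$ at $z=0,\pi$. Here $P\in(0,\infty)$ is the Prandtl number, $R=r^2$, and $\pi^4R$ is the Rayleigh number.

The conducting state loses stability to the horizontal wave number $\kappa$ at a value $R=R_0(\kappa)$. Steady *rolls* $U_*(x_1,z)$ of period $2\pi/\kappa$ bifurcate there. The set of $(\kappa,R)$ for which they are stable is the *Busse balloon*.

### Previous results

Schlüter, Lortz and Busse [1] predicted a stable band near onset, using formal expansions with numerically evaluated coefficients. The closest rigorous results are the following.

- Bifurcation and stability with fixed periods or in bounded containers were studied by Yudovich, Kirchgässner–Kielhöfer, Ma–Wang and others; see [2,3].
- Kagei and von Wahl [4] proved the Eckhaus criterion for two-dimensional disturbances.
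- For stress-free plates, Mielke [5] proved Eckhaus, zigzag and skew-varicose instabilities. Podvigina [6] gave an exhaustive asymptotic analysis of linear stability in that case. There a mean flow destabilizes all rolls near onset when $P<0.782\ldots$, so the existence of stable rolls is not automatic.
- For the planar Swift–Hohenberg equation, Mielke [7] characterized spectral stability and Uecker [8] proved diffusive stability, following Schneider [9]. See [10] for recent progress on the complex Ginzburg–Landau equation.

For rigid plates, recent bifurcation results [11,12] still take the inequality $g>1$ for the cross-roll coefficient from numerical computation. To my knowledge, no roll solution of (1) has been proved stable, even spectrally, against all three-dimensional disturbances of the infinite layer.

### New results

Proposition 3 shows that $R_0$ has a unique, nondegenerate minimum $R_c=R_0(\kappa_c)$. For $R>R_0(\kappa)$ put

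$$\nu=\frac{R_0(\kappa)-R_c}{R-R_0(\kappa)}.$$

Let $g(c)$ be the cubic coupling coefficient of two roll systems whose wave vectors make an angle with cosine $c$. It is defined in (7). Put

$$g_*=\min_{|c|\le1}g(c),\qquad \nu_*=\min\{\tfrac12,\ g_*-1\}.$$

Let $\mathcal H$ be the space of $L^2(\Omega)$ fields with $\nabla\cdot u=0$ and $u_3=0$ on the plates. A roll is *spectrally stable* if the linearization of (1) in $\mathcal H$ has no spectrum in $\operatorname{Re}\lambda>0$.

**Theorem 1.** We have $\inf_{P>0}\nu_*>0$. For each $P>0$ there is an analytic function $\kappa_Z(R)=\kappa_c+O(R-R_c)$ with the following property. For every $\eta\in(0,\nu_*)$ there is $\delta>0$ such that, whenever $R_0(\kappa)<R<R_c+\delta$:

1. the roll is spectrally stable if $\kappa\ge\kappa_Z(R)$ and $\nu\le\nu_*-\eta$;
2. the roll is spectrally unstable if $\kappa<\kappa_Z(R)$ or $\nu\ge\nu_*+\eta$.

In particular, for every $P$ there is a stable band of width comparable to $\sqrt{R-R_c}$.

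**Theorem 2.** Fix a roll as in case 1, with $\kappa>\kappa_Z(R)$. Let $V_0\in\mathcal H\cap H_0^1\cap H^2\cap L^1$, and suppose that $E_0=\|V_0\|_{H^2}+\|V_0\|_{L^1}$ is sufficiently small. Then the solution $U_*+V$ of (1) with $V(0)=V_0$ is global, and

$$\|V(t)\|_{H^1}\lesssim E_0(1+t)^{-1/2},\qquad \|V(t)\|_{L^\infty}\lesssim E_0(1+t)^{-1}.$$

Moreover, there is a phase $\phi(x,t)$ with $\|V-\phi\,\partial_1U_*\|_{H^1}\lesssim E_0(1+t)^{-1}$.

The constant $\delta$ is not explicit. We also do not determine the sign of $\kappa_Z(R)-\kappa_c$, so the particular roll $\kappa=\kappa_c$ is not classified.

### Method

We follow the approach that Yang, Rademacher and Siero [13] used for reaction–diffusion stripes, which goes back to Mielke [5,7]. It combines Lyapunov–Schmidt reduction with Floquet–Bloch decomposition, keeps amplitude and wave number independent, and expands the spectrum attached to the translation mode. As in [13], this captures the displacement of the zigzag boundary caused by the quadratic terms.

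Two further ingredients are needed. First, the pressure makes the Bloch problem discontinuous at zero Bloch vector. We resolve this in polar coordinates and control the singular terms by symmetry. Second, long waves are not the only possible instabilities, and we must prove $g(c)>1$ for all angles and all $P$. We reduce this to a comparison of just two angles.

## 2. The neutral curve

Write $\langle f,h\rangle=\frac2\pi\int_0^\pi f\bar h\,dz$. For $U=(u,\theta)$ and $V=(v,\psi)$, set

$$
m(U,V)=\int P^{-1}u\cdot\bar v+\theta\bar\psi,\qquad
a_r(U,V)=\int\nabla U:\nabla\bar V-r(\theta\bar v_3+u_3\bar\psi),
$$

$$N(U,V)=(u\cdot\nabla)V+(v\cdot\nabla)U.$$

For periodic fields and Bloch waves, $\int$ denotes $\frac2\pi\int_0^\pi dz$ of the horizontal mean. The weak form of (1) is $m(U_t+\frac12N(U,U),V)+a_r(U,V)=0$.

Let $k=\rho\omega\ne0$ with $|\omega|=1$. The solenoidal fields with wave vector $k$ that vanish on the plates are

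$$
e^{ik\cdot x}\,(i\omega\varphi'+\omega^\perp\chi,\ \rho\varphi,\ \psi),\qquad
(\varphi,\chi,\psi)\in H_0^2\times H_0^1\times H_0^1. \tag{2}
$$

The three entries are horizontal velocity, vertical velocity and temperature. With $p=\rho^2$,

$$
a_r=\|\varphi''-p\varphi\|^2+\|\chi'\|^2+p\|\chi\|^2+\|\psi'\|^2+p\|\psi\|^2-2r\rho\operatorname{Re}\langle\varphi,\psi\rangle. \tag{3}
$$

The value $R_0(|k|)$ is the threshold at which this form ceases to be positive.

**Proposition 3.** $R_0$ has a unique minimizer $\kappa_c$, near which it is analytic, and $R_0''(\kappa_c)>0$. Moreover,

$$R_c<19,\qquad s:=\kappa_c^2\in[7/8,\,9/8].$$

For $|k|=\kappa_c$ and $r=r_c=\sqrt{R_c}$, the kernel of (3) is one-dimensional.

*Proof.* Let $0\le R\le19$. We treat the no-slip condition as a constraint on a sine series, as in the classical methods of Jeffreys and Weinstein. Write $w=\rho\varphi=\sum w_n\sin nz$. Minimizing (3) over $\chi$ and $\psi$ leaves

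$$p^{-1}\sum_{n\ge1} d_n|w_n|^2,\qquad d_n=(n^2+p)^2-\frac{Rp}{n^2+p}.$$

The constraints are $\sum_{n\text{ odd}}nw_n=\sum_{n\text{ even}}nw_n=0$.

Since $p/(n^2+p)^3\le4/(27n^4)$, we have $d_n>0$ for $n\ge2$. In this proof, primes on $d_n,T,Y,f$ denote $p$-derivatives. We have $d_n''\ge2$ for all $n$. For $n\ge3$,

$$
\max\{n^4,\ 0.96(n^2+p)^2\}\le d_n\le n^4(1+p/9)^2,\qquad
0<\frac{d_n'}{d_n}\le L:=\frac{2}{0.96(9+p)}.
$$

Let $\sum^*$ run over odd $n\ge3$, and put

$$T={\sum}^*\frac{n^2}{d_n},\qquad Y=\frac1T,\qquad t_n=\frac{Yn^2}{d_n}.$$

Then $\sum^*t_n=1$. Since $\sum^*n^{-2}=\pi^2/8-1$,

$$4.27<Y<4.28(1+p/9)^2. \tag{4}$$

By Cauchy–Schwarz, the constrained minimum of $\sum d_n|w_n|^2$ with $w_1=1$ equals $f(p,R):=d_1+Y$. It is attained only at

$$w=\sin z-{\sum}^*\frac{t_n}{n}\sin nz. \tag{5}$$

Thus the sign of $f$ decides whether (3) is positive.

We have $T''\le2L^2T$ and $T\ge9/(9+p)^2$. Hence $Y''\ge-2L^2/T>-1$, and so $f''>1$. Also:

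- $\partial_Rf<0$ for $p>0$;
- $f>0$ if $R=0$, if $p=0$, or if $p$ is large;
- $f(1,19)<0$, by (4).

So there is a first $R_c<19$ at which $\min_pf=0$. Strict convexity gives a unique minimizer $s$. The implicit function theorem gives analyticity of $R_0$ and $R_0''(\kappa_c)>0$.

Eliminating $R_c$ from $f=f'=0$ gives

$$(2s-1)(1+s)^2=Y-s(1+s)Y',\qquad 0<Y'\le LY.$$

If $s\le7/8$, the left side is below $2.64$ and the right side exceeds $2.78$. If $s\ge9/8$, the left side exceeds $4.4(1+s/9)^2>Y$. Both cases are impossible. ∎

For $(p,r)$ near $(s,r_c)$, let $\Lambda(p,r)$ be the lowest eigenvalue of $a_r$ relative to $m$ at $|k|^2=p$. It is simple and analytic. Its eigenfunction is

$$e_k=e^{ik\cdot x}(ikw'/p,\ w,\ \theta),\qquad m(e_k,e_k)=1,$$

where $w$ and $\theta$ are real and symmetric about $z=\pi/2$. Note that $\overline{e_k}=e_{-k}$.

At $(s,r_c)$, we take $w$ to be a positive multiple of (5). Then

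$$(s-\partial_z^2)^2w=r_cs\,\theta,\qquad (s-\partial_z^2)\theta=r_cw.$$

At this point $\Lambda=\Lambda_p=0$, and

$$\alpha:=-\Lambda_r=2\langle w,\theta\rangle>0,\qquad \beta:=\tfrac12\Lambda_{pp}>0.$$

## 3. The cross-roll inequality

Throughout this section $r=r_c$ and $|k|=|l|=\kappa_c$. Put $c=k\cdot l/s$ and $Q=|k+l|^2=2s(1+c)$.

### 3.1 The coefficient

Direct calculation gives

$$
N(e_k,e_l)=e^{i(k+l)\cdot x}\Big(\tfrac{i(k+l)}s(ww''-cw'^2),\ \ 2(1-c)ww',\ \ 2(w\theta'-cw'\theta)\Big).
$$

Pair this with a field (2) of wave vector $k+l$, and write $v=\sqrt Q\,\varphi$. The result is

$$\ell_c(v,\psi)=\ell_c^u(v)+\ell_c^\theta(\psi)=\frac1{sP}\langle G_c,v'\rangle+2\langle K_c,\psi\rangle,$$

where

$$G_c=ww''-cw'^2-s(1-c)w^2,\qquad K_c=w\theta'-cw'\theta.$$

Equation (1) has the symmetry $S$ that reflects $z\mapsto\pi-z$ and changes the signs of $u_3$ and $\theta$. Since $Se_k=-e_k$, the field $N(e_k,e_l)$ is $S$-invariant. For $S$-invariant fields, $\varphi$ and $\psi$ contain only the modes $\sin2jz$, so (3) is coercive on them.

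Let $W_{kl}$ be the $S$-invariant solution of $a_{r_c}(W_{kl},\cdot)=m(N(e_k,e_l),\cdot)$, and put

$$F(c)=a_{r_c}(W_{kl},W_{kl}).$$

For $l=-k$ we use (2) with $\rho=0$. In that case $W_{k,-k}$ is a pure temperature profile, independent of $k$ and $\omega$. The function $F$ is continuous on $[-1,1]$.

Polarizing the energy identity $m(N(U,U),U)=0$ for real solenoidal $U$ gives

$$m(N(e_{-k},W_{kl}),e_l)+m(N(e_{-l},W_{kl}),e_k)=-F(c).$$

The horizontal reflection exchanging $k$ and $l$ shows that the two terms on the left are equal. Hence

$$m(N(e_{-k},W_{kl}),e_l)=-\tfrac12F(c). \tag{6}$$

As in the formal theory [1], the cubic coefficients will turn out to be

$$\gamma=\frac{2F(-1)+F(1)}4,\qquad \gamma\,g(c)=\frac{F(-1)+F(c)+F(-c)}2. \tag{7}$$

**Proposition 4.** $\gamma>0$, and $\inf\{g(c):|c|\le1,\ P>0\}>1$.

The rest of this section proves the proposition. The main task is to show $2F(c)+2F(-c)>F(1)$. This inequality is homogeneous, so here we normalize $e_k$ independently of $P$.

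### 3.2 Reduction to two angles

Below, $(v,\psi)\in H_0^2\times H_0^1$ is real and contains only the modes $\sin2jz$. For $c>-1$ we have $F(c)=\sup\ell_c^2/A_Q$, where

$$QA_Q=\|v''\|^2+Q\big(2\|v'\|^2+\|\psi'\|^2-2r_c\langle v,\psi\rangle\big)+Q^2\big(\|v\|^2+\|\psi\|^2\big).$$

The middle bracket is nonnegative, because $\|v'\|\ge2\|v\|$, $\|\psi'\|\ge2\|\psi\|$ and $R_c<32$. Hence $QA_Q\le4sA_{4s}$.

Let $|\cdot|$ be the Hilbert norm dual to $A_{4s}$. Then

$$F(c)\ge\tfrac{1+c}2|\ell_c|^2,\qquad F(1)=|\ell_1|^2.$$

Since $\ell_c$ is affine in $c$,

$$\tfrac{1+c}2|\ell_c|^2+\tfrac{1-c}2|\ell_{-c}|^2=(1-c^2)|\ell_0|^2+c^2|\ell_1|^2.$$

Therefore

$$2F(c)+2F(-c)-F(1)\ge(1-c^2)\big(2|\ell_0|^2-|\ell_1|^2\big)+c^2|\ell_1|^2. \tag{8}$$

### 3.3 Removing the Prandtl number

Write $A_{4s}=A^u(v)+A^\theta(\psi)-2r_c\langle v,\psi\rangle$, with

$$A^u=\frac{\|v''-4sv\|^2}{4s},\qquad A^\theta=\|\psi'\|^2+4s\|\psi\|^2.$$

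We have

$$A^uA^\theta\ge\frac{16(1+s)^3}{s}\|v\|^2\|\psi\|^2\ge6R_c\|v\|^2\|\psi\|^2.$$

Thus $A_{4s}\ge\frac12A^u+\frac23A^\theta$. Using the norms dual to $A^u$ and $A^\theta$,

$$|\ell_1|^2\le2|\ell_1^u|^2+\tfrac32|\ell_1^\theta|^2.$$

Take $v_0=\frac12\sin2z-\frac14\sin4z$ and $\psi_0=\sin2z$. We prove below that $\ell_0^u(v_0)>0$, that $\ell_0^\theta(\psi_0)>0$, and that

$$\frac{\ell_0^u(v_0)^2}{A^u(v_0)}>|\ell_1^u|^2,\qquad
\frac{\ell_0^\theta(\psi_0)^2}{A^\theta(\psi_0)}>\frac34|\ell_1^\theta|^2. \tag{9}$$

These facts imply the proposition. Since $\langle v_0,\psi_0\rangle>0$, testing with positive multiples of $v_0$ and $\psi_0$ shows that $|\ell_0|^2$ is at least the sum of the two left sides in (9). Hence

$$2|\ell_0|^2-|\ell_1|^2\gtrsim1+P^{-2}.$$

Next, $K_1\not\equiv0$, because $w'(0)=0<\theta'(0)$. Also $G_1$ is not constant, because its coefficient $q_1$ in §3.5 is positive. So $F(1)=|\ell_1|^2\gtrsim1+P^{-2}$. Finally $0<\gamma\lesssim1+P^{-2}$, and (8) gives the claim.

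The inequalities (9) do not involve $P$. They are unchanged if $w$ and $\theta$ are rescaled separately.

### 3.4 The thermal inequality

Normalize $w=\sin z-h$ and $\theta=\sin z-y$. By (5), the sine coefficients of $h$ and $y$ are

$$h_n=\frac{t_n}{n},\qquad y_n=\tau_nh_n,\qquad \tau_n=\frac{1+s}{n^2+s}\qquad(n\ge3\text{ odd}).$$

The bounds of Section 2 give

$$t_3\le\frac{4.28}{9\cdot0.96}<\frac12,\qquad t_n\le\frac{5.42}{n^2},\qquad 0.189<\tau_3<0.21,\qquad \tau_n<0.09\quad(n\ge5).$$

It follows that $\sum^*\tau_nt_n\le0.15$ and

$$\sum_{n\ge5}h_n^2\le5.42^2\Big(\frac{\pi^6}{960}-1-3^{-6}\Big)<0.0023.$$

Consequently,

$$\|h\|<0.18,\qquad \|h-y\|^2<0.021,\qquad \|y'\|\le0.15,\qquad \theta^2+\theta'^2\le1.15^2.$$

Since $K_1=(h-y)'\theta-(h-y)\theta'$, integration by parts and Cauchy–Schwarz give

$$\langle K_1,\psi\rangle^2=\langle h-y,\ \theta\psi'+2\theta'\psi\rangle^2\le0.021\cdot1.15^2\max(1,s^{-1})\,A^\theta(\psi).$$

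On the other hand,

$$\langle K_0,\psi_0\rangle=\frac12-\frac{h_3}2(1-3\tau_3)+\langle hy',\psi_0\rangle\ge\frac12-\frac{0.433}{12}-0.027>0.43.$$

We have $A^\theta(\psi_0)\max(1,s^{-1})=(4+4s)\max(1,s^{-1})<8.58$. The second inequality in (9) now follows from

$$\tfrac34\cdot0.021\cdot1.15^2\cdot8.58<0.18<0.43^2.$$

### 3.5 The velocity inequality

**A cosine expansion.** Return first to the original relative normalization of $w$ and $\theta$. Since $|\sin nz|\le n\sin z$, formula (5) gives $w\ge0$. The maximum principle then gives $\theta\ge0$ and $\theta'(0)>0$.

Put $\zeta=sw-w''$. Then $(s-\partial_z^2)\zeta=r_cs\theta$ and $\zeta(0)=\zeta(\pi)\le0$. So $\zeta$ is the sum of a positive Dirichlet solution and a nonpositive multiple of $\cosh\kappa_c(z-\pi/2)$. Hence $\zeta'(0)>0$.

Write

$$w=C-\sum_{m\ge1}b_m\cos2mz,\qquad C=\sum_{m\ge1} b_m,\qquad \mu_m=4m^2+s.$$

Testing the equations for $w,\zeta,\theta$ against $\cos2mz$ gives

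$$b_m=\frac4\pi\,\frac{\zeta'(0)\mu_m+r_cs\,\theta'(0)}{\mu_m^3-R_cs}.$$

Thus $\mu_m^2b_m$ is positive and decreasing in $m$.

Now normalize $b_1=1$ and write $b=b_2$. Then $b_m\le(\mu_1/\mu_m)^2\le1.65\,m^{-4}$. Using $\sum_{m\ge3}m^{-4}<0.02$, we obtain

$$b<0.09,\qquad \sum_{m\ge3}b_m<\frac b2,\qquad C<1.123,\qquad \Big(\sum_{m\ge3}m^4b_m^2\Big)^{1/2}<0.234. \tag{10}$$

**A lower bound at $c=0$.** Put $J_0=\frac14\langle G_0,v_0'\rangle$. Since $G_0=-w\zeta$, multiplying the two series gives

$$
\begin{aligned}
4J_0={}&C\big(4+2s-(16+2s)b\big)+2+\tfrac s2\\
&-\tfrac12\sum_{m\ge1}(\mu_m+\mu_{m+1})b_mb_{m+1}+\tfrac12\sum_{m\ge1}(\mu_m+\mu_{m+2})b_mb_{m+2}.
\end{aligned}
$$

By monotonicity, the $m$-th term of the last sum dominates the $(m+1)$-st term of the preceding sum. Using $C\ge1+b$, we get

$$4J_0\ge6+\tfrac52s-(22+s)b-(16+2s)b^2\ge8.16\,(1-3b). \tag{11}$$

**An upper bound at $c=1$.** For $j\ge1$, the coefficient of $\cos2jz$ in $G_1/4$ is

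$$q_j=Cj^2b_j-\frac12\sum_{m\ge1}(2m+j)^2b_mb_{m+j}-\frac12\sum_{\substack{m+n=j\\ n>m\ge1}}(n-m)^2b_mb_n.$$

By (10),

$$0<1-\tfrac92b-2(0.123)(0.234)\le q_1\le C-\tfrac92b\le1-3b.$$

We estimate the three terms of $q_j$ in $\ell^2(j\ge2)$, using Minkowski's inequality for the sums.

- The first term has squared norm at most $1.123^2(0.36^2+0.234^2)<0.24$.
- In the second term, $\frac12(2m+j)^2$ is at most $\frac89(m+j)^2$ for $m=1$, and at most $2(m+j)^2$ otherwise. Its norm is therefore at most $(\frac89+2\cdot0.123)\,0.234<0.27$.
- The third term has norm at most $\frac{1.123}2(0.09^2+0.234^2)^{1/2}<0.15$.

The first term has the opposite sign to the other two. Hence

$$\sum_{j\ge2}q_j^2<0.24+0.42^2<0.42.$$

**Comparison.** Let $\xi_j=j^2/(j^2+s)^2$. If $v'=\sum v_j\cos2jz$, then $sA^u(v)=\sum v_j^2/\xi_j$. By Cauchy–Schwarz, the first inequality in (9) follows from

$$J_0^2>(\xi_1^{-1}+\xi_2^{-1})\sum_{j\ge1}\xi_jq_j^2.$$

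Here $0.59<\xi_2/\xi_1<0.69$, and $\xi_j\le\xi_2$ for $j\ge2$. So the right side is at most $2.7(1-3b)^2+1.7\cdot0.42$. By (11), the left side is at least $4.16(1-3b)^2$. Finally,

$$1.46\,(1-3b)^2\ge1.46\cdot0.73^2>0.77>1.7\cdot0.42.$$

This proves (9), and with it Proposition 4. ∎

## 4. The rolls and their Bloch reduction

### 4.1 The rolls

Consider real fields that are independent of $x_2$, have $u_2=0$, are $2\pi/\kappa$-periodic, and are invariant under reflection in $x_1$. After rescaling the period, the steady weak equation is analytic in $H^1$. At $(\kappa_c,r_c)$ its linearization has a one-dimensional kernel.

Write $e_\pm=e_{(\pm\kappa,0)}$. Lyapunov–Schmidt reduction gives

$$U_*=\varepsilon(e_++e_-)+\varepsilon^2U_2,\qquad
U_2\big|_{\kappa=\kappa_c,\,\varepsilon=0}=-W_{+-}-\tfrac12(W_{++}+W_{--}). \tag{12}$$

By (6), the reduced equation is $\Lambda(\kappa^2,r)+\varepsilon^2(\gamma+o(1))=0$. It determines $r$ and $U_*$ as analytic functions of $(\kappa,\varepsilon)$. The rolls are smooth by elliptic regularity.

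Changing the sign of $\varepsilon$ translates the roll by half a period, so $r$ is even in $\varepsilon$. Since $\alpha,\gamma>0$, the quantity $\varepsilon^2$ is analytic in $(\kappa,R)$, and it is positive exactly when $R>R_0(\kappa)$. We take $\varepsilon>0$.

As $R\downarrow R_c$ with $R_0(\kappa)<R$, we have $\kappa\to\kappa_c$ and $\varepsilon\to0$. By the definition of $\nu$,

$$\beta(\kappa^2-s)^2=\nu\gamma\varepsilon^2(1+o(1)),\qquad
\alpha(r-r_c)=(1+\nu)\gamma\varepsilon^2(1+o(1)). \tag{13}$$

### 4.2 Bloch waves in polar coordinates

A Bloch wave with Bloch vector $\sigma\in[-\kappa/2,\kappa/2]\times\mathbb R$ has the wave vectors $k_j=\sigma+(j\kappa,0)$, $j\in\mathbb Z$. We identify it with its periodic factor, a function of $(x_1,z)$ on one cell. The eigenvalue problem is given by the form

$$\mathcal T(\lambda)(V,V')=\lambda\,m(V,V')+a_r(V,V')+m(N(U_*,V),V').$$

Write $\sigma=\rho\omega$, allowing either sign of $\rho$. Parametrize each Fourier mode by (2). For $j\ne0$ use $(|k_j|,k_j/|k_j|)$. For $j=0$ use the independent parameters $(\rho,\omega)$.

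This identifies the solenoidal $H_0^1$ Bloch waves with one fixed Hilbert space, analytically in $(\kappa,\rho,\omega)$, **including at $\rho=0$**. At $\rho=0$ the space consists of the periodic solenoidal fields whose mean flow has zero flux in the direction $\omega$. We include these limit problems from now on.

The form $\mathcal T(\lambda)$ is coercive plus compact. It is therefore an analytic Fredholm family of index zero.

Testing with $V'=V$ gives the following two facts.

- In $\operatorname{Re}\lambda\ge-1$, the resolvents exist and are uniformly bounded when $|\sigma|+|\lambda|$ is large.
- As $R\downarrow R_c$, eigenvalues with $\operatorname{Re}\lambda\ge-\varepsilon^2$ tend to zero. Indeed, $a_{r_c}\ge0$, and the last term of $\mathcal T$ is $O(\varepsilon)\|V\|_{H^1}^2$.

By compactness in $(\rho,\omega)$, absence of eigenvalues in $\operatorname{Re}\lambda>0$ implies spectral stability in $\mathcal H$. Conversely, an eigenvalue at $\sigma\ne0$ belongs to the spectrum in $\mathcal H$, by continuity in $\sigma$.

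### 4.3 The reduced matrix

Fix a limiting Bloch vector $\sigma^0$, and let

$$J=\{j:\ |\sigma^0+(j\kappa_c,0)|=\kappa_c\}.$$

We call $(\lambda,\varepsilon,\kappa,\sigma)=(0,0,\kappa_c,\sigma^0)$ the base point. If $J$ is empty, there are no eigenvalues near it.

Otherwise, $a_{r_c}$ is coercive on the $m$-orthogonal complement of $\{e_{k_j}\}_{j\in J}$. Eliminating this complement gives an analytic matrix $E(\lambda)$, the Schur complement of $\mathcal T(\lambda)$. Near the base point, the eigenvalues are the zeros of $\det E$.

**Lemma 5.** We have

$$E(\lambda)=\lambda I+\operatorname{diag}\big(\Lambda(|k_j|^2,r)\big)_{j\in J}+\varepsilon^2\mathcal N, \tag{14}$$

with $\mathcal N$ analytic. Let $c_j=(k_j)_1/\kappa_c$. At the base point,

$$
\mathcal N=\gamma\operatorname{diag}(g(c_j))\quad\text{if }\sigma^0\ne0,\qquad
\mathcal N=\gamma\begin{pmatrix}2&1\\1&2\end{pmatrix}\quad\text{if }\sigma^0=0,\text{ for every }\omega.
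$$

*Proof.* The forms $m$ and $a_r$ are block diagonal. The terms $m(N(e_\pm,e_{k_j}),e_{k_i})$ of order $\varepsilon$ vanish by the symmetry $S$. This gives (14).

At the base point, the $(i,j)$ entry of $\mathcal N$ is

$$m(N(U_2,e_{k_j}),e_{k_i})-m\big(N(e_++e_-,\ W_{+,k_j}+W_{-,k_j}),\ e_{k_i}\big).$$

By (6) and (12), the diagonal entries are $\gamma g(c_j)$.

An off-diagonal entry can be nonzero only if $|i-j|=2$. Then $k_i$ and $k_j$ are antipodal points of the critical circle, which forces $\sigma^0=0$ and $J=\{\pm1\}$. In that case the entry is $\frac14F(1)+\frac12F(-1)=\gamma$, and $g(\pm1)=2$. ∎

### 4.4 Long waves and the mean flow

Let $\sigma^0=0$. Use the basis $f_{1,2}=(e_{k_1}\pm e_{k_{-1}})/\sqrt2$, and put

$$\delta_\pm=\Lambda(\kappa^2\pm2\kappa\sigma_1+|\sigma|^2,\,r)-\Lambda(\kappa^2,r),\qquad
\delta_e=\frac{\delta_++\delta_-}2,\qquad \delta_o=\frac{\delta_+-\delta_-}2.$$

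Then

$$E(\lambda)=E(0)+\lambda\big(I+O(\varepsilon^2)\big),\qquad
E(0)=\begin{pmatrix}\delta_e&\delta_o\\ \delta_o&\delta_e\end{pmatrix}+\varepsilon^2n. \tag{15}$$

The matrix $n$ is analytic in $(\kappa,\varepsilon,\rho,\omega)$ and equals $\operatorname{diag}(2\gamma,0)$ at the base point. It need not be smooth in $\sigma$. The next lemma replaces smoothness.

**Lemma 6.** There is an analytic function $n_*(\kappa,\varepsilon^2)$ such that, uniformly near the base point,

$$n_{12},\,n_{21}=O(|\sigma_1|),\qquad n_{22}=n_*\sigma_2^2+O(\sigma_1^2+\sigma_2^4).$$

If $\sigma_1=0$, then $E(\lambda)$ is diagonal.

*Proof.* Reflection in $x_2$ shows that $E$ is even in $\sigma_2$. Reflection in $x_1$ exchanges the two critical modes. So the diagonal entries of $E$ are even in $\sigma_1$, and the off-diagonal entries are odd.

In polar coordinates, $n_{22}$ is therefore even in each of $\rho,\omega_1,\omega_2$. The off-diagonal entries are odd in $\rho$ and odd in $\omega_1$, so they are $O(|\rho\omega_1|)$.

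The translation mode $\partial_1U_*$ has zero horizontal mean. Hence it lies in the kernel of $\mathcal T(0)$ at $\rho=0$, for every $\omega$. Its critical component is a nonzero multiple of $f_2$. So $n_{22}=0$ at $\rho=0$.

It follows that $n_{22}=\rho^2\tilde n(\rho,\omega)$, where $\tilde n$ is analytic and even in $\rho,\omega_1,\omega_2$. Thus

$$\tilde n=n_*+O(\rho^2+\omega_1^2),\qquad n_*=\tilde n(0,(0,1)).$$

Multiplying by $\rho^2$ gives the expansion. Translation by half a period shows that $E$ is even in $\varepsilon$. ∎

Define the zigzag coefficient

$$D=\Lambda_p(\kappa^2,r)+\varepsilon^2n_*.$$

It is analytic in $(\kappa,R)$. At $(\kappa_c,R_c)$ it vanishes, and $\partial_\kappa D=4\beta\kappa_c>0$. Its zero set defines the analytic curve $\kappa_Z(R)$, and $D$ has the sign of $\kappa-\kappa_Z(R)$.

Set

$$X=4\beta\kappa^2\sigma_1^2,\qquad Z=D\sigma_2^2+\beta\sigma_2^4,\qquad B=2\kappa\sigma_1(D+2\beta\sigma_2^2),$$

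$$M=\begin{pmatrix}2\gamma\varepsilon^2+X+Z&B\\ B&X+Z\end{pmatrix}.$$

**Lemma 7.** Let $R\downarrow R_c$, with $\nu$ bounded and $|\sigma_1|+\sigma_2^2=O(\varepsilon)$. Then

$$E(0)-M=\begin{pmatrix}o(\varepsilon^2)&O(\varepsilon^2|\sigma_1|)\\ O(\varepsilon^2|\sigma_1|)&O(\varepsilon)(\sigma_1^2+\sigma_2^4)\end{pmatrix}, \tag{16}$$

and

$$\det M=2\gamma\varepsilon^2\big[(1-2\nu+o(1))X+Z\big]+(X-Z)^2. \tag{17}$$

*Proof.* By (13), $\kappa-\kappa_c=O(\varepsilon)$ and $r-r_c=O(\varepsilon^2)$. Hence $D=2\beta(\kappa^2-s)+O(\varepsilon^2)$, and

$$D^2/\beta=4\nu\gamma\varepsilon^2+o(\varepsilon^2).$$

Taylor expansion of $\Lambda$ gives

$$\delta_e=\Lambda_p(\kappa^2,r)\sigma_2^2+\beta\sigma_2^4+X+O(\varepsilon)(\sigma_1^2+\sigma_2^4),\qquad
\delta_o=B+O(\varepsilon^2|\sigma_1|).$$

Together with Lemma 6, this gives (16). The identity $B^2=X(D^2/\beta+4Z)$ gives (17). ∎

## 5. Proof of Theorem 1

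The uniform positivity of $\nu_*$ is Proposition 4.

### Stability

Assume $D\ge0$ and $\nu\le\nu_*-\eta$. We claim that there is $c_0>0$ such that, for small $R-R_c$, every Bloch eigenvalue satisfies

$$\operatorname{Re}\lambda\le-c_0\min\{\varepsilon^2,\ \sigma_1^2+D\sigma_2^2+\sigma_2^4\}. \tag{18}$$

This includes the limit problems at $\rho=0$.

Suppose not. Then there is a sequence of counterexamples with $R\downarrow R_c$ and $c_0\downarrow0$. Along it $\lambda\to0$ and $\operatorname{Re}\lambda\ge-o(\varepsilon^2)$. We may assume $(\rho,\omega)$ converges, so that $\sigma\to\sigma^0$. By (13),

$$\Lambda(|k_j|^2,r)\ge-(1+\nu+o(1))\gamma\varepsilon^2\qquad(j\in J). \tag{19}$$

After passing to a subsequence, one of three cases holds.

**Case 1: $\sigma^0\ne0$.** By Lemma 5 and (19), the Hermitian part of $E(\lambda)$ is at least $(g_*-1-\nu-o(1))\gamma\varepsilon^2I$. This is positive definite, a contradiction.

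**Case 2: $\sigma^0=0$ and $(|\sigma_1|+\sigma_2^2)/\varepsilon\to\infty$.** Consider the Hermitian part of $\varepsilon^{-2}E(\lambda)$ in the basis of (14). Since $\max_\pm|k_{\pm1}|^2-s\gg\varepsilon$, one diagonal entry tends to $+\infty$. By (19), the other is at least $(1-\nu-o(1))\gamma\ge\gamma/2$. The off-diagonal entries are bounded. So the matrix is positive definite, again a contradiction.

**Case 3: $|\sigma_1|+\sigma_2^2=O(\varepsilon)$.** Here $Z\ge0$ and $M_{11}\asymp\varepsilon^2$. Since $\nu\le\frac12-\eta$, formula (17) gives $\det M\gtrsim M_{11}M_{22}$. Therefore

$$\langle Mv,v\rangle\gtrsim\varepsilon^2|v_1|^2+(X+Z)|v_2|^2\qquad(v\in\mathbb C^2).$$

By (16), it follows that $\langle(E(0)-M)v,v\rangle=o(1)\langle Mv,v\rangle$.

Take a unit vector $v\in\ker E(\lambda)$. Then (15) gives

$$\lambda(1+O(\varepsilon^2))=-(1+o(1))\langle Mv,v\rangle.$$

Since $X+Z=O(\varepsilon^2)$, we obtain $-\operatorname{Re}\lambda\gtrsim X+Z$ along the sequence. This contradicts the choice of the sequence.

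This proves (18), and hence spectral stability.

We record one more consequence. At $\rho=0$,

$$E(\lambda)=\operatorname{diag}\big(\lambda+(2\gamma+o(1))\varepsilon^2,\ \ \lambda(1+O(\varepsilon^2))\big). \tag{20}$$

So for every $\omega$, zero is an algebraically simple eigenvalue, and it is the only eigenvalue in $\operatorname{Re}\lambda\ge0$.

### Instability

**Zigzag.** Suppose $D<0$, and take $\sigma_1=0$. Then $E$ is diagonal, and

$$E_{22}=\lambda(1+O(\varepsilon^2))+D\sigma_2^2+O(\sigma_2^4).$$

For small $\sigma_2\ne0$, the implicit function theorem gives a zero with $\operatorname{Re}\lambda>0$.

For the remaining assertion, suppose that there is a sequence of spectrally stable rolls with $R\downarrow R_c$ and $\nu\to\nu_\infty\in(\nu_*,\infty]$.

**Cross-roll.** Suppose $\nu_\infty>g_*-1$. Since $g$ is even and continuous, there is $c\in(0,1)\setminus\{\frac12\}$ with $g(c)<1+\nu_\infty$. Choose $\sigma$ so that one $k_j$ equals $\kappa_c(c,\sqrt{1-c^2})$. Then $J$ has one element.

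Put $h=(1+\nu)\gamma\varepsilon^2$, which tends to zero. By (13) and (14),

$$h^{-1}E(h\lambda)\to\lambda-1+\frac{g(c)}{1+\nu_\infty}$$

locally uniformly in $\lambda$. Hurwitz's theorem gives an unstable eigenvalue, a contradiction.

**Eckhaus.** Otherwise $\frac12<\nu_\infty<\infty$. Take $\sigma_2=0$, and choose $\sigma_1$ so that $X=(2\nu_\infty-1)\gamma\varepsilon^2$. By Lemma 7, along a subsequence $\varepsilon^{-2}E(\varepsilon^2\lambda)\to\lambda I+M_\infty$. Here $M_\infty$ is real symmetric and

$$\det M_\infty=-\gamma^2(2\nu_\infty-1)^2<0.$$

Hurwitz's theorem again gives an unstable eigenvalue. ∎

## 6. Proof of Theorem 2

Fix the roll. Constants may now depend on it. The perturbation $V=(v,\psi)$ solves

$$V_t+\mathcal LV=-\Pi(v\cdot\nabla)V,$$

where $\Pi$ is the orthogonal projection onto $\mathcal H$.

The Stokes operator in the layer has as its domain the solenoidal fields in $H^2\cap H_0^1$ [14]. The operator $\mathcal L$ is a first-order perturbation of the Stokes and Dirichlet operators. So $-\mathcal L$ generates an analytic semigroup, with domain $\mathcal H\cap H^2\cap H_0^1$ [15].

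We separate critical and damped modes, in the spirit of [8,9]. The argument uses only Lipschitz bounds along rays in $\sigma$, which is what the mean flow allows.

Write the Bloch decomposition as $V=\int e^{i\sigma\cdot x}\tilde V(\sigma)\,d\sigma$. It satisfies Plancherel's identity and turns products into convolutions. Also $\|\tilde V(\sigma)\|_{L^1(\text{cell})}\lesssim\|V\|_{L^1(\Omega)}$.

### 6.1 Linear estimates

By (18), (20) and compactness in $(\rho,\omega)$, there are $\rho_0\in(0,\kappa/4)$ and $c_1>0$ with the following properties.

- For $|\sigma|\le\rho_0$, there is a simple eigenvalue $\lambda_\sigma$ near zero, uniformly separated from the others, with $\operatorname{Re}\lambda_\sigma\le-c_1|\sigma|^2$.
- All other eigenvalues, for all $\sigma$, lie in $\operatorname{Re}\lambda\le-3c_1$.

The resolvent and its adjoint, as maps $L^2(\text{cell})\to H^1(\text{cell})$, are analytic in $(\rho,\omega)$. So the Riesz projection of $\lambda_\sigma$ has the form $m(\cdot,\Psi_\sigma)\Phi_\sigma$, where

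$$\|\Phi_\sigma-\partial_1U_*\|_{H^1}+\|\Psi_\sigma-\Psi_{0,\omega}\|_{H^1}\lesssim|\sigma|. \tag{21}$$

Here $\Psi_{0,\omega}$ spans the adjoint kernel at $\rho=0$, and it may depend on $\omega$.

Differentiating the eigenvalue equations in $x_1$ bounds $\partial_1\Phi_\sigma$ and $\partial_1\Psi_\sigma$ uniformly in $H^1$. Since the cell is two-dimensional, $\Phi_\sigma$ and $\Psi_\sigma$ are uniformly bounded in $L^\infty$.

Define

$$A(\sigma)=\mathbf 1_{|\sigma|\le\rho_0}\,m(\tilde V(\sigma),\Psi_\sigma),\qquad
V_c=\int e^{i\sigma\cdot x}A(\sigma)\Phi_\sigma\,d\sigma,\qquad V_s=V-V_c.$$

Then

$$\|A\|_\infty\lesssim\|V\|_{L^1},\qquad \|V_c\|_{H^1}\lesssim\|A\|_2,\qquad \|V_c\|_\infty\lesssim\|A\|_1. \tag{22}$$

The projection $P_s:V\mapsto V_s$ commutes with $\mathcal L$. On its range, the resolvent is uniformly bounded in $\operatorname{Re}\lambda\ge-2c_1$, by the same compactness argument. So the analytic semigroup decays exponentially there.

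Put $\|V\|_{\mathcal X}=\|V\|_{H^1}+\|V\|_\infty$. The interpolation inequality $\|V\|_{\mathcal X}\lesssim\|V\|_2^{1/4}\|V\|_{H^2}^{3/4}$ gives

$$\|e^{-t\mathcal L}P_sV\|_{\mathcal X}\lesssim t^{-3/4}e^{-c_1t}\|V\|_2,\qquad
\|e^{-t\mathcal L}P_sV_0\|_{\mathcal X}\lesssim e^{-c_1t}\|V_0\|_{H^2}. \tag{23}$$

### 6.2 A cancellation

Quadratic terms are critical for diffusion in two dimensions, so we need a gain. Differentiate the steady equation twice in $x_1$. At $\rho=0$ this gives

$$\mathcal T(0)(\partial_1^2U_*,\cdot)=-2\,m\big((\partial_1u_*\cdot\nabla)\partial_1U_*,\ \cdot\big).$$

The field $\partial_1^2U_*$ has zero horizontal mean, so it is admissible for every $\omega$. Hence

$$m\big((\partial_1u_*\cdot\nabla)\partial_1U_*,\ \Psi_{0,\omega}\big)=0\qquad\text{for every }\omega. \tag{24}$$

Let $V,V'$ have critical coefficients $A,A'$. Let $\mathcal B(V,V')$ be the critical coefficient of $\Pi(v\cdot\nabla)V'$. Since $\rho_0<\kappa/4$,

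$$\mathcal B(V_c,V_c')(\sigma)=\int\mathcal K(\sigma,\sigma')\,A(\sigma-\sigma')A'(\sigma')\,d\sigma'.$$

The kernel $\mathcal K$ is the pairing of $\Psi_\sigma$ with the advection of the Bloch wave $\Phi_{\sigma'}$ by the velocity of $\Phi_{\sigma-\sigma'}$. By (21) and (24),

$$|\mathcal K(\sigma,\sigma')|\lesssim|\sigma'|+|\sigma-\sigma'|.$$

We estimate the terms containing $V_s$ or $V_s'$ by the first bound in (22). The projection $\Pi$ can be dropped there, because $\Psi_\sigma$ is solenoidal. Altogether,

$$
\|\mathcal B(V,V')\|_\infty\lesssim
\big\||\sigma|A\big\|_2\|A'\|_2+\|A\|_2\big\||\sigma|A'\big\|_2
+\|V_s\|_{H^1}\|V'\|_{H^1}+\|V\|_{H^1}\|V_s'\|_{H^1}. \tag{25}
$$

### 6.3 The fixed point

For continuous paths in $\mathcal H\cap H_0^1\cap L^\infty$, put

$$
\|V\|_*=\sup_{t\ge0}\Big[(1+t)^{1/2}\|A\|_2+(1+t)\Big(\big\||\sigma|A\big\|_2+\|A\|_1+\|V_s\|_{\mathcal X}\Big)\Big].
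$$

On the disc $|\sigma|\le\rho_0$,

$$\|e^{\lambda_\sigma t}\|_2\lesssim(1+t)^{-1/2},\qquad
\big\||\sigma|e^{\lambda_\sigma t}\big\|_2+\|e^{\lambda_\sigma t}\|_1\lesssim(1+t)^{-1}.$$

With (22) and (23), this gives $\|e^{-t\mathcal L}V_0\|_*\lesssim E_0$.

By (25) and the bound $\|(v\cdot\nabla)V'\|_2\le\|V\|_\infty\|V'\|_{H^1}$,

$$\|\mathcal B(V,V')(t)\|_\infty+\|(v\cdot\nabla)V'(t)\|_2\lesssim(1+t)^{-3/2}\|V\|_*\|V'\|_*.$$

For $a\in\{\frac12,1\}$ we have

$$\int_0^t(1+t-\tau)^{-a}(1+\tau)^{-3/2}\,d\tau\lesssim(1+t)^{-a}.$$

Use this for the critical part of Duhamel's integral, and (23) for the damped part. We obtain

$$\Big\|\int_0^te^{-(t-\tau)\mathcal L}\,\Pi(v\cdot\nabla)V'\,d\tau\Big\|_*\lesssim\|V\|_*\|V'\|_*.$$

For small $E_0$, the contraction principle gives a global mild solution with $\|V\|_*\lesssim E_0$. By standard parabolic regularity [15], it is the unique strong solution. The two decay estimates follow from (22).

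Finally, put $\phi=\int e^{i\sigma\cdot x}A\,d\sigma$. By (21),

$$\|V-\phi\,\partial_1U_*\|_{H^1}\lesssim\big\||\sigma|A\big\|_2+\|V_s\|_{H^1}\lesssim E_0(1+t)^{-1}.\qquad∎$$

## References

1. A. Schlüter, D. Lortz, F. Busse, On the stability of steady finite amplitude convection, *J. Fluid Mech.* 23 (1965).
2. K. Kirchgässner, H. Kielhöfer, Stability and bifurcation in fluid dynamics, *Rocky Mountain J. Math.* 3 (1973).
3. T. Ma, S. Wang, Dynamic bifurcation and stability in the Rayleigh–Bénard convection, *Commun. Math. Sci.* 2 (2004).
4. Y. Kagei, W. von Wahl, The Eckhaus criterion for convection roll solutions of the Oberbeck–Boussinesq equations, *Int. J. Non-Linear Mech.* 32 (1997).
5. A. Mielke, Mathematical analysis of sideband instabilities with application to Rayleigh–Bénard convection, *J. Nonlinear Sci.* 7 (1997).
6. O. Podvigina, On stability of rolls near the onset of convection in a layer with stress-free boundaries, arXiv:1003.2579.
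7. A. Mielke, Instability and stability of rolls in the Swift–Hohenberg equation, *Comm. Math. Phys.* 189 (1997).
8. H. Uecker, Diffusive stability of rolls in the two-dimensional real and complex Swift–Hohenberg equation, *Comm. Partial Differential Equations* 24 (1999).
9. G. Schneider, Diffusive stability of spatial periodic solutions of the Swift–Hohenberg equation, *Comm. Math. Phys.* 178 (1996).
10. E. Bukieda, Nonlinear diffusive stability at the Eckhaus boundary in the case of short-wave destabilization, arXiv:2612.07647.
11. M. Haragus, G. Iooss, Bifurcation of symmetric domain walls for the Bénard–Rayleigh convection problem, *Arch. Ration. Mech. Anal.* 239 (2021).
12. G. Iooss, Existence of orthogonal domain walls in Bénard–Rayleigh convection, arXiv:2410.08594.
13. J. Yang, J. D. M. Rademacher, E. Siero, The impact of advection on large-wavelength stability of stripes near planar Turing instabilities, arXiv:1912.11294.
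14. T. Abe, Y. Shibata, On a resolvent estimate of the Stokes equation on an infinite layer, *J. Math. Soc. Japan* 55 (2003).
15. D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.
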